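\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\boldsymbol{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cerny}{\v{C}ern\'y}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}

\title{A smaller cubic bound for modular coincidences and reset words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if some power of an admissible primitive lattice substitution
system with $m$ components has a modular coincidence, then this happens for
an exponent of at most $(\gamma+o(1))m^3$, where
$\gamma=\frac18+\frac{\sqrt3}{576}<0.12801$. We prove the same bound for the
shortest reset word of an arbitrary synchronizing automaton with $m$ states,
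where the best coefficient known was $0.1654$. The main tool is an inequality
of Cauchy--Davenport type for pairs of states which are slow to merge. The
conjectured quadratic bound remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For substitution point sets supported on a lattice, pure point diffraction
can be read off from the substitution rule. By a theorem of Lee, Moody and
Solomyak \cite{LMS03}, it is equivalent to the occurrence of a \emph{modular
coincidence} in some power of the substitution. Frettl\"oh and Sing
\cite[Theorem 4.5]{FS07} showed that, for an admissible system with $m$
components, the first such power is bounded by a quantity of order $2^m$.
They conjectured that the optimal bound is quadratic in $m$
\cite[Section 5]{FS07}.

Two other lines of work bear on this question. Akiyama and Lee
\cite[Remark 1]{AL11} decide whether a coincidence exists by iterating each
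overlap of two tiles quadratically often. This concerns pairs of colors, and
it does not give a quadratic bound for the power in which all colors of a
coset have merged. That power is essentially the length of a shortest
\emph{reset word} of a finite automaton, for which \Cerny\ conjectured the
bound $(m-1)^2$, see \cite{Cer64}. Pin and Frankl \cite{Pin83,Fra82} proved
the bound $(m^3-m)/6$. The coefficient $1/6$ was lowered to $0.1664$ by
Szyku{\l}a \cite{Szy18} and to $0.1654$ by Shitov \cite{Shi19}, and the
survey \cite{Szy26} lists the latter as the current record. Both
improvements use avoiding words. The conjectured linear bound for words
avoiding a state would give $7/48\approx0.1458$, see
\cite[Section 2.2]{Szy26}.

Here we obtain, for reset words and for modular coincidences, the bound
\[
 (\gamma+o(1))\,m^3,\qquad
 \gamma:=\frac18+\frac{\sqrt3}{576}=0.128007\ldots
\]
No hypothesis on the automaton or on the size of its alphabet is needed. The
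idea is to pass to a set $R$ of states on which all short words are almost
injective, so that they behave like a transitive permutation group. If a set
$S\subset R$ cannot be compressed quickly, then every state is slow to merge
with about $\min\{2\#S,\#R\}$ others. The factor $2$ is the source of the
improvement.

Several ingredients are borrowed. Behague and Johnson \cite{BJ22} used the
minimal rank of short words to bound degrees in a graph of pairs, and hence
rendezvous times; Lemma \ref{lem:small} counts edges in the same manner. The
factor $2$ is obtained by adapting the intersection--union transform and the
method of atoms from additive combinatorics and from the theory of transitive
graphs, see \cite{Kem56,Wat70,Ham84}. Prolonging a Frankl--Pin sequence by
unused pairs, as in Lemma \ref{lem:large}, is an idea of Kisielewicz and
Szyku{\l}a \cite{KS14}.

Section \ref{sec:basics} fixes the notation and translates substitutions into
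automata. Section \ref{sec:tools} collects the known facts that we use.
Section \ref{sec:main} contains the inequality of Cauchy--Davenport type
(Proposition \ref{prop:double}) and the bounds for reset words and modular
coincidences (Theorems \ref{thm:reset} and \ref{thm:modcoinc}). Section
\ref{sec:complex} comments on what is left open, and the examples in Section
\ref{sec:examples} show that the two problems cannot be separated.

\section{Basic Definitions, Substitutions and Automata}\label{sec:basics}

We write $\#A$ for the cardinality of a set $A$, and $|w|$ for the length of
a word $w$. The empty word is allowed. A \emph{pair} is a set with two
elements.

\begin{defi}
An \emph{automaton} consists of a set $X$ of $m$ \emph{states} and a finite
alphabet whose letters act as maps $X\to X$. Words act from the right, written
$x\mapsto xw$. The \emph{rank} of $w$ is $\#(Xw)$. A \emph{reset word} is a
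word of rank one, and the automaton is \emph{synchronizing} if it has one. It
is \emph{strongly connected} if for all $x,y\in X$ there is a word $w$ with
$xw=y$.
\end{defi}

In the last condition one can always take $|w|<m$. For substitutions we
follow \cite{LMS03,FS07}.

\begin{defi}
Let $L\subset\R^d$ be a lattice and $Q$ an expansive linear map with
$QL\subset L$. Let $\V=(V_1,\ldots,V_m)$ be a partition of $L$ into nonempty
sets, and let $\Phi=(\Phi_{ij})$ be an $m\times m$ matrix of finite sets of
maps $f_z\colon x\mapsto Qx+z$. Then $(\V,\Phi)$ is a \emph{lattice
substitution system (LSS)} with $m$ components if
\[
 V_i=\bigcup_{j=1}^m\ \bigcup_{f\in\Phi_{ij}}f(V_j)\qquad(1\le i\le m),
\]
with disjoint unions. It is \emph{primitive} if the matrix $(\#\Phi_{ij})$ is
primitive. It is \emph{admissible} if all the translations $z$ belong to one
system $D$ of representatives of $L/QL$.
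\end{defi}

The points of $V_i$ are said to have \emph{color} $i$. Let $L'$ be the group
generated by all the sets $V_i-V_i$. The power $\Phi^k$ admits a \emph{modular
coincidence} if $a+Q^kL'\subset V_i$ for some $a\in L$ and some $i$. The least
such $k\ge0$, if there is one, is denoted by $\kappa(\V,\Phi)$.

Let $(\V,\Phi)$ be admissible. For each color $j$ and each $z\in D$ there is
exactly one $i$ with $f_z\in\Phi_{ij}$. Putting $jz:=i$ defines an automaton
with states $X=\{1,\ldots,m\}$ and alphabet $D$. For $a\in L$, the set
$\Psi_0[a]$ of all colors occurring on $a+L'$ is called a \emph{base set}.
Each $V_i$ lies in one coset of $L'$, so the base sets form a partition of
$X$ with one part for each coset. The second claim below is
\cite[Theorem 4.4]{FS07}.

\begin{lemma}\label{lem:dictionary}
Let $(\V,\Phi)$ be an admissible primitive LSS.
\begin{enumerate}
\item Its automaton is strongly connected, and every word maps each base set
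into a base set.
\item $\Phi^k$ admits a modular coincidence if and only if $\#(Bw)=1$ for some
base set $B$ and some word $w$ of length $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Strong connectivity follows from primitivity. If $x,y$ have the same color,
then so do $f_z(x)$ and $f_z(y)$. Hence $QL'\subset L'$ and
$f_z(a+L')\subset f_z(a)+L'$, which proves (1). For $w=z_1\cdots z_k$ put
$f_w=f_{z_k}\circ\cdots\circ f_{z_1}$. Every point of $L$ is of the form
$f_w(a)$ with $|w|=k$ and $a\in L$. The colors on the coset
$f_w(a)+Q^kL'=f_w(a+L')$ form the set $\Psi_0[a]w$. This proves (2).
\end{proof}

\section{Merging Times}\label{sec:tools}

For states $x,y$, let $\tau(x,y)$ be the least length of a word $w$ with
$xw=yw$. In a synchronizing automaton it is always finite. For $\#S\ge2$, put
\[
 \tau(S):=\min\{\tau(x,y)\mid x,y\in S,\ x\ne y\}.
\]
This is the least length of a word $w$ with $\#(Sw)<\#S$. Clearly,
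\begin{equation}\label{eq:lipschitz}
 \tau(xw,yw)\ge\tau(x,y)-|w| .
\end{equation}
If $a_1\cdots a_T$ is a shortest word merging $x$ and $y$, then the images of
$x,y$ under $a_1\cdots a_i$ have merging time exactly $T-i$. Thus,
\begin{equation}\label{eq:path}
 \text{for each integer $0\le t\le T$, at least $t$ pairs $E$ satisfy
 $\tau(E)\le t$.}
\end{equation}
In particular, $T\le\binom m2$. Next, we recall the standard linear algebra
argument of the subject, compare \cite{Kar03}.

\begin{lemma}\label{lem:linear}
Let $p_1,\ldots,p_s\in X$ and $Y\subset X$. If $\#\{i\mid p_iw\in Y\}=1$ for
all words $w$ with $|w|<m$, then this holds for all words $w$.
\end{lemma}

\begin{proof}
Let the letters act linearly on $\R^X$ by $e_x\mapsto e_{xa}$. Let $U_j$ be
the span of the vectors $\sum_ie_{p_iw}$ with $|w|\le j$. If $U_j=U_{j+1}$,
then $U_j$ is invariant under all letters. Since $\dim U_0=1$, the space
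$U_{m-1}$ therefore contains these vectors for all $w$. By assumption, the
linear form $\xi\mapsto s\sum_{y\in Y}\xi_y-\sum_{x\in X}\xi_x$ vanishes on
$U_{m-1}$.
\end{proof}

The only deeper result that we need is the following case of Frankl's theorem
on two families of sets.

\begin{thm}[\cite{Fra82}]\label{thm:frankl}
Let $E_1,\ldots,E_t$ be pairs, and let $H_1,\ldots,H_t$ be sets with at most
$b$ elements each. Suppose that $E_i\cap H_i=\varnothing$ for all $i$, and
$E_j\cap H_i\ne\varnothing$ for all $i<j$. Then $t\le\binom{b+2}{2}$. \qed
\end{thm}

\section{Main Results}\label{sec:main}

Up to Theorem \ref{thm:reset}, we consider a strongly connected synchronizing
automaton with $m$ states. Fix a number $\delta\le2^{-9}$ whose reciprocal is a
positive integer, and put
\[
 \sigma:=\delta^{1/9},\qquad \eps:=\delta^2/50,\qquad N:=\eps^{-3},\qquad
 h:=m/N=\eps^3m .
\]
We always assume that $m$ is sufficiently large in terms of $\delta$ alone.
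The first step is to find a scale at which the minimal rank hardly changes.

\begin{lemma}\label{lem:plateau}
There are an integer $\ell$ with $m\le\ell\le5^Nm$ and a word $v$ with
$|v|\le\ell$ such that the set $R:=Xv$ satisfies
\begin{equation}\label{eq:injective}
 \#(Aw)\ge\#A-h\qquad\text{for all $A\subset R$ and all words $w$ with
 $|w|\le4\ell$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_j$ be the least rank of a word of length at most $5^jm$. Since
$m\ge\rho_0\ge\cdots\ge\rho_N\ge1$, there is $j<N$ with
$\rho_j-\rho_{j+1}\le h$. Put $\ell=5^jm$, and let $v$ be a word of length at
most $\ell$ and rank $\rho_j$. If $|w|\le4\ell$, then
\[
 \#R-h\le\rho_{j+1}\le\#(Rw)\le\#(Aw)+\#(R\setminus A). \qedhere
\]
\end{proof}

We fix $\ell$, $v$ and $R$, and write
\[
 n:=\#R=(1-r)m,\qquad \Lambda:=5N\ell .
\]
Note that $\Lambda$ is at most linear in $m$. Let $\Gamma$ consist of the empty
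word and all words $wv$ with $|w|<m$, and let
$\Gamma^2:=\{gg'\mid g,g'\in\Gamma\}\supset\Gamma$. These words map $R$ into
$R$. Their lengths are at most $2\ell$ for $\Gamma$ and at most $4\ell$ for
$\Gamma^2$, so \eqref{eq:injective} applies to them. Moreover,
\begin{equation}\label{eq:transitive}
 \text{for all $p,z\in R$ there is $g\in\Gamma$ with $pg=z$,}
\end{equation}
since we can move $p$ to a preimage of $z$ under $v$, and then apply $v$.

The next statement is the central one.

\begin{prop}\label{prop:double}
Let $S\subset R$ with $\#S\ge2$, and let $T=\tau(S)$. For every $z\in X$ there
is a set $F_z\subset X$ such that
\[
 \#F_z\ge\min\{2\#S,\,n\}-\delta m\qquad\text{and}\qquad
 \tau(z,q)>T-\Lambda\quad\text{for all }q\in F_z .
\]
If $z\in R$, then one can choose $F_z\subset R$.
\end{prop}

\begin{proof}
It suffices to find one state $p\in R$ and one set $F\subset R$ with
\begin{equation}\label{eq:goal}
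 \#F\ge\min\{2\#S,\,n\}-\tfrac12\delta m,\qquad
 \tau(p,q)\ge T-(4N+2)\ell\quad(q\in F).
\end{equation}
Indeed, choose a word $g$ with $pg=z$ and $|g|\le2\ell$, taking $g\in\Gamma$ if
$z\in R$. By \eqref{eq:lipschitz} and \eqref{eq:injective}, the set $F_z=Fg$
has the required properties. We may assume $\#S\ge\delta m/4$, since otherwise
$F=\varnothing$ will do.

\smallskip
\emph{Step 1: An extremal choice.} For $A\subset R$, define the weight
$\omega(A):=\#A+\eps(\#A)^2/m$. We have $\#A\le\omega(A)\le\#A+\eps m\le2m$.
Lowering the cardinality by $j$ lowers the weight by at most $2j$, and
\begin{equation}\label{eq:convex}
 \omega(A_1\cap A_2)+\omega(A_1\cup A_2)=\omega(A_1)+\omega(A_2)
 +\frac{2\eps}{m}\,\#(A_1\setminus A_2)\,\#(A_2\setminus A_1).
\end{equation}
For nonempty sets $A,B\subset R$, not necessarily disjoint, put
\[
 \theta(A,B):=\min\bigl(\{T\}\cup\{\tau(a,b)\mid a\in A,\ b\in B,\ a\ne b\}\bigr).
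\]
By \eqref{eq:lipschitz}, we have $\theta(Ag,Bg)\ge\theta(A,B)-|g|$ for
$g\in\Gamma^2$. Now choose nonempty sets $A,B\subset R$ which maximize
\[
 \omega(A)+\omega(B)+\frac h\ell\,\theta(A,B),
\]
and name them so that $\#A\le\#B$. Write $W=\omega(A)+\omega(B)$ and
$\theta=\theta(A,B)$. Comparison with $(S,S)$ gives
$W\ge2\#S+(T-\theta)h/\ell$. Since $\theta\le T$ and $W\le4m$, it follows that
\begin{equation}\label{eq:start}
 \#A+\#B\ge2\#S-2\eps m,\qquad \theta\ge T-4N\ell .
\end{equation}
If $\#A\le7\eps m$, then any $p\in A$ and $F=B\setminus\{p\}$ satisfy
\eqref{eq:goal}, because $9\eps m+1\le\delta m/2$. So we assume from now on
that $\#B\ge\#A>7\eps m$.

\smallskip
\emph{Step 2: Images of $A$ which meet are almost equal.} Let
$g_1,g_2\in\Gamma^2$, and put $A_i=Ag_i$ and $B_i=Bg_i$. We claim that if
$A_1\cap A_2\ne\varnothing$, then the four numbers
\[
 \alpha_1=\#(A_1\setminus A_2),\quad \alpha_2=\#(A_2\setminus A_1),\quad
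 \beta_1=\#(B_1\setminus B_2),\quad \beta_2=\#(B_2\setminus B_1)
\]
are at most $3\eps m$.

By \eqref{eq:injective}, we have $\omega(A_i)\ge\omega(A)-2h$ and
$\omega(B_i)\ge\omega(B)-2h$. If $a\in A_1\cap A_2$ and $b\in B_1\cup B_2$,
then $(a,b)\in A_i\times B_i$ for some $i$. Thus
$\theta(A_1\cap A_2,B_1\cup B_2)\ge\theta-4\ell$, and maximality yields
\begin{equation}\label{eq:first}
 \omega(A_1\cap A_2)+\omega(B_1\cup B_2)\le W+4h .
\end{equation}
Suppose that $B_1$ and $B_2$ are disjoint. Each has at least $6\eps m$
elements, so \eqref{eq:convex} gives
\[
 \omega(B_1\cup B_2)\ge2\omega(B)-4h+\frac{2\eps}{m}(6\eps m)^2\ge W+68h ,
\]
contrary to \eqref{eq:first}. Hence $B_1\cap B_2\ne\varnothing$, and the
argument for \eqref{eq:first} also shows that
$\omega(A_1\cup A_2)+\omega(B_1\cap B_2)\le W+4h$. Adding the two inequalities
and using \eqref{eq:convex}, we obtain
\[
 2W-8h+\frac{2\eps}{m}(\alpha_1\alpha_2+\beta_1\beta_2)\le2W+8h ,
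\]
that is, $\alpha_1\alpha_2+\beta_1\beta_2\le8\eps^2m^2$. By
\eqref{eq:injective}, $|\alpha_1-\alpha_2|\le h$ and $|\beta_1-\beta_2|\le h$.
So all four numbers are at most $\sqrt8\,\eps m+h\le3\eps m$, as claimed.

\smallskip
\emph{Step 3: All these images meet.} For $g,g'\in\Gamma^2$, write $g\sim g'$
if $Ag\cap Ag'\ne\varnothing$. If $g\sim g'\sim g''$, then Step 2 gives
$\#(Ag\setminus Ag'')\le6\eps m<\#(Ag)$. Hence $\sim$ is an equivalence
relation. By \eqref{eq:transitive}, the sets $Ag$ with $g\in\Gamma$ cover $R$,
so every class contains a word from $\Gamma$. Let $g_1,\ldots,g_s\in\Gamma$
represent the classes. Let $C$ be the union of the sets $Ag$ with $g\sim g_1$.
Note that $Ag\cap C=\varnothing$ whenever $g\not\sim g_1$.

Let $g\in\Gamma$ and $i\ne j$. As $Ag_i$ and $Ag_j$ are disjoint subsets of
$R$, \eqref{eq:injective} gives
\[
 \#(Ag_ig\cup Ag_jg)\ge2\#A-3h>\#A+3\eps m .
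\]
By Step 2, this implies $g_ig\not\sim g_jg$. Therefore $g_1g,\ldots,g_sg$
again represent all $s$ classes.

Fix $p_0\in A$ and put $p_i=p_0g_i$. We have just shown that for every word $w$
with $|w|<m$, exactly one of the states $p_1wv,\ldots,p_swv$ lies in $C$. By
Lemma \ref{lem:linear}, applied to $Y=\{x\in X\mid xv\in C\}$, the same is true
for every word $w$. For a reset word, these $s$ states are all equal. Hence
$s=1$.

\smallskip
\emph{Step 4: Averaging.} For each $z\in R$, choose $g_z\in\Gamma$ with
$z\in Ag_z$. By Step 3, $g_z$ is equivalent to the empty word. So
$\#(B\setminus Bg_z)\le3\eps m$ by Step 2. Also,
$\#B\ge\#S-\eps m\ge\delta m/5$ by \eqref{eq:start}. Consequently, there is
$p\in B$ such that $p\notin Bg_z$ for at most $3\eps m^2/\#B\le0.3\,\delta m$
states $z\in R$. Put
\[
 F=\{z\in R\mid z\ne p,\ p\in Bg_z\}.
\]
Then $\#F\ge n-\delta m/2$, and each $z\in F$ satisfies
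$\tau(p,z)\ge\theta(Ag_z,Bg_z)\ge\theta-2\ell$. In view of \eqref{eq:start},
this proves \eqref{eq:goal}.
\end{proof}

We apply the proposition in two ways, according to the size of $S$. For
$0\le y\le1-r$, put
\[
 \varphi(y):=\min\Bigl\{\frac{1-y}{2},\
 \frac{(1-r)(1-r-y)}{2}+r(1-y)\Bigr\}
 =\frac{1-y}{2}-\frac r2\max\{y-r,0\}.
\]
This function is nonnegative and decreasing.

\begin{lemma}\label{lem:small}
If $S\subset R$ and $2\le\#S\le n/2$, then
$\tau(S)\le\bigl(\varphi(2\#S/m)+2\delta\bigr)m^2$.
\end{lemma}

\begin{proof}
Put $y=2\#S/m$ and $t=\tau(S)-\Lambda$. Let $G$ be the graph on $X$ whose edges
are the pairs $E$ with $\tau(E)\le t$. By \eqref{eq:path}, it has at least $t$
edges. By Proposition \ref{prop:double}, all degrees in $G$ are at most
$(1-y+\delta)m$, and each vertex of $R$ has at most $(1-r-y+\delta)m$ neighbors
in $R$. The first fact gives $t\le\frac12(1-y+\delta)m^2$. Counting the edges
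inside $R$ and the edges meeting $X\setminus R$ separately gives
\[
 t\le\tfrac12(1-r)(1-r-y+\delta)m^2+r(1-y+\delta)m^2 .
\]
Thus $t\le(\varphi(y)+\delta)m^2$. Finally, $\Lambda\le\delta m^2$.
\end{proof}

If $\#S>n/2$, the proposition says that $R$ contains only few pairs which merge
in time $\tau(S)-\Lambda$. To use this, we need a form of Theorem
\ref{thm:frankl} that tolerates a few exceptions. It follows by random
sampling.

\begin{lemma}\label{lem:sampling}
Let $0\le c\le1$, and let $E_1,\ldots,E_t\subset X$ be distinct pairs. Let
$E_i\subset J_i\subset X$ with $\#J_i\ge(1-c)m$. Suppose that, for each $i$,
every state belongs to at most $\delta m$ of the pairs $E_j$ with $j>i$ and
$E_j\subset J_i$. Then $t\le(\frac12c^2+4\sigma)m^2$.
\end{lemma}

\begin{proof}
Put $M=\sigma^{-3}$. Form a random set $Y\subset X$ by including each state
independently with probability $M/m$. Call an index $i$ \emph{good} if
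\begin{enumerate}
\item[(a)] $E_i\subset Y$,
\item[(b)] $\#(Y\setminus J_i)\le(c+\sigma)M$, and
\item[(c)] no pair $E_j$ with $j>i$ is contained in $J_i\cap Y$.
\end{enumerate}
For the good indices, the pairs $E_i$ and the sets $H_i=Y\setminus J_i$ satisfy
the assumptions of Theorem \ref{thm:frankl}. Since $\sigma M\ge2$, there are at
most $\frac12(c+2\sigma)^2M^2$ good indices.

The probability of (a) is $(M/m)^2$. Condition on (a). The variable
$\#(Y\setminus J_i)$ has mean at most $cM$ and variance at most $M$. By
Chebyshev's inequality, (b) fails with probability at most
$1/(\sigma^2M)=\sigma$. Among the pairs $E_j\subset J_i$ with $j>i$, at most
$2\delta m$ share one state with $E_i$, and at most $\delta m^2/2$ are disjoint
from $E_i$. So (c) fails with probability at most
\[
 2\delta M+\tfrac12\delta M^2=2\sigma^6+\tfrac12\sigma^3\le\sigma .
\]
Taking expectations, we get $(1-2\sigma)t\le\frac12(c+2\sigma)^2m^2$. The claim
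follows, because $t\le m^2/2$ and $\sigma\le1/2$.
\end{proof}

From now on, let
\[
 n'=(1-c)m
\]
be the least rank of a word of length at most $m^2$. As $|v|\le m^2$, we have
$n'\le n$ and $c\ge r$.

\begin{lemma}\label{lem:large}
Assume that $n>\delta m+1$. If $S\subset R$ and $\#S>n/2$, then
\[
 \tau(S)\le\Bigl(r\Bigl(c-\frac r2\Bigr)+5\sigma\Bigr)m^2 .
\]
\end{lemma}

\begin{proof}
Let $t$ be the least integer such that some $z\in R$ satisfies $\tau(z,q)\le t$
for more than $\delta m$ states $q\in R\setminus\{z\}$. It exists since
$n>\delta m+1$, and Proposition \ref{prop:double} shows that
$\tau(S)<t+\Lambda$. By the minimality of $t$, there is a pair $E_0\subset R$
with $\tau(E_0)=t$, and
\begin{equation}\label{eq:sparse}
 \text{every state lies in at most $\delta m$ pairs $E\subset R$ with
 $\tau(E)<t$.}
\end{equation}
Let $a_1\cdots a_t$ be a word merging $E_0$. For $1\le i<t$, put
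\[
 E_i=E_0a_1\cdots a_i,\qquad J_i=Ra_1\cdots a_i .
\]
Then $E_i\subset J_i$ and $\tau(E_i)=t-i$. Moreover, $\#J_i\ge n'$, because the
word $va_1\cdots a_i$ has length at most $\ell+\binom m2\le m^2$.

Choose for each state of $J_i$ one preimage in $R$ under $a_1\cdots a_i$. If
$j>i$ and $E_j\subset J_i$, then the chosen preimages of the elements of $E_j$
form a pair in $R$ with merging time at most $i+t-j<t$. By \eqref{eq:sparse},
every state belongs to at most $\delta m$ such pairs $E_j$. So our sequence
satisfies the assumptions of Lemma \ref{lem:sampling}.

We prolong it at the front. Choose $R'\subset R$ with $\#R'=n-n'$. List all
pairs $E\subset R'$ with $\tau(E)\ge t$ in any order, and assign to $E$ the set
$J_E=(R\setminus R')\cup E$, which has $n'+2$ elements. By \eqref{eq:sparse},
there are at least $\binom{n-n'}{2}-\delta m^2/2$ of these new pairs. They are
distinct from $E_1,\ldots,E_{t-1}$, and $J_E$ contains no new pair except $E$.
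Since $J_E\subset R$, \eqref{eq:sparse} also shows that every state lies in at
most $\delta m$ of the pairs $E_i$ contained in $J_E$. Thus Lemma
\ref{lem:sampling} applies to the prolonged sequence, and gives
\[
 t-1+\binom{n-n'}{2}-\frac{\delta m^2}{2}\le\Bigl(\frac{c^2}{2}+4\sigma\Bigr)m^2 .
\]
Now use $n-n'=(c-r)m$ and $\frac12c^2-\frac12(c-r)^2=r(c-\frac r2)$. The
remaining terms, including $\Lambda$, add up to at most $\sigma m^2$ for large
$m$.
\end{proof}

It remains to add up the costs of the single compressions.

\begin{thm}\label{thm:reset}
Let $\gamma=\frac18+\frac{\sqrt3}{576}$. For every $\eta>0$ there is $m_0$ such
that every synchronizing automaton with $m\ge m_0$ states has a reset word of
length at most $(\gamma+\eta)m^3$.
\end{thm}

\begin{proof}
First let the automaton be strongly connected. Choose $\delta$ such that
$6\sigma\le\eta/2$, and keep the notation from above. If $n\le\delta m+1$, we
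apply $v$ and then merge the states of $R$ one pair at a time. This gives a
reset word of length at most $\ell+\delta m\binom m2\le\gamma m^3$. So assume
$n>\delta m+1$.

We start with a word of length at most $m^2$ and rank $n'$. Suppose that the
current image $S$ has $s\ge2$ elements. We append $v$. Either the image becomes
smaller, or $Sv$ is a subset of $R$ with $s$ elements, and we make it smaller by
appending a word of length $\tau(Sv)$. In this way we obtain a reset word of
length at most
\[
 m^2+m\ell+\sum_{s=2}^{n'}\tau_s,\qquad\text{where }
 \tau_s:=\max\{\tau(S)\mid S\subset R,\ \#S=s\}.
\]
For $s\le n/2$ we use Lemma \ref{lem:small}. Since $\varphi$ is nonnegative and
decreasing,
\[
 \frac1m\sum_{2\le s\le n/2}\varphi\Bigl(\frac{2s}{m}\Bigr)
 \le\frac12\int_0^{1-r}\varphi(y)\,dy
 =\frac{1-r^2}{8}-\frac r8\max\{1-2r,0\}^2 .
\]
For $n/2<s\le n'$ we use Lemma \ref{lem:large}. There are at most
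$\max\{\frac{1+r}{2}-c,\,0\}\,m+1$ such values of $s$. The numbers $c-\frac r2$
and $\frac{1+r}{2}-c$ have sum $\frac12$, so
\[
 r\Bigl(c-\frac r2\Bigr)\max\Bigl\{\frac{1+r}{2}-c,\,0\Bigr\}\le\frac r{16}.
\]
For large $m$, the reset word therefore has length at most
$(\beta(r)+6\sigma)m^3$, where
\[
 \beta(r):=\frac{1-r^2}{8}-\frac r8\max\{1-2r,0\}^2+\frac r{16}.
\]
If $r\ge\frac12$, then $\beta(r)=\frac18+\frac1{16}r(1-2r)\le\frac18$. If
$r\le\frac12$, we put $x=4r-1\in[-1,1]$ and find
\[
 \beta(r)=\frac18+\frac{x(1-x^2)}{128}\le\frac18+\frac{\sqrt3}{576}=\gamma ,
\]
with equality at $x=1/\sqrt3$. So the bound $(\gamma+\eta/2)m^3$ holds for all
strongly connected synchronizing automata with at least $m_1$ states, for some
$m_1$ depending only on $\eta$.

Now consider an arbitrary synchronizing automaton. Let $X_0$ be the set of all
states that are the image of $X$ under some reset word. It is invariant under
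all letters, and the automaton restricted to $X_0$ is strongly connected and
synchronizing. Every state is mapped into $X_0$ by a word of length less than
$m$. Hence some word of length at most $m^2$ maps $X$ into $X_0$. We follow it
by a reset word for $X_0$, which needs at most $(\gamma+\eta/2)m^3$ letters if
$\#X_0\ge m_1$, and at most $m_1^3$ letters otherwise. For large $m$, the total
is at most $(\gamma+\eta)m^3$.
\end{proof}

For substitutions, we still have to treat the case of several base sets.

\begin{thm}\label{thm:modcoinc}
For every $\eta>0$ there is $m_0$ with the following property. Let $(\V,\Phi)$
be an admissible primitive LSS with $m\ge m_0$ components, in any dimension and
with any expansion. If some power of $\Phi$ admits a modular coincidence, then
\[
 \kappa(\V,\Phi)\le\Bigl(\frac18+\frac{\sqrt3}{576}+\eta\Bigr)m^3 .
\]
If $L'\ne L$, then even $\kappa(\V,\Phi)\le m^3/8$, without any restriction on
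$m$.
\end{thm}

\begin{proof}
If $L'=L$, then $X$ is the only base set. By Lemma \ref{lem:dictionary},
$\kappa(\V,\Phi)$ is the length of a shortest reset word, and Theorem
\ref{thm:reset} applies.

Let $L'\ne L$. Then there is a base set $B$ with $b:=\#B\le m/2$. By
assumption, some word maps some base set $B_0$ to a single color. By Lemma
\ref{lem:dictionary}(1), every base set can be mapped into $B_0$. Hence any two
colors in a common base set can be merged. A shortest merging word passes
through distinct pairs, each contained in a base set. So its length is at most
$\binom b2+\binom{m-b}{2}$. Every image of $B$ lies in a base set, and $b-1$
such merges reduce $B$ to one color. With $x=b/m$, we get
\[
 \kappa(\V,\Phi)\le\tfrac12x\bigl(x^2+(1-x)^2\bigr)m^3\le\tfrac18m^3 ,
\]
since $x(x^2+(1-x)^2)$ is increasing and $x\le\frac12$.
\end{proof}

Assume, as in \cite{FS07}, that every finite cluster of $\V$ occurs in some
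iterate of a single colored point. Then \cite[Theorem 5.12]{LMS03} states that
three conditions are equivalent: all $V_i$ are regular model sets; $\V$ is pure
point diffractive; some power of $\Phi$ admits a modular coincidence. By Lemma
\ref{lem:dictionary}, a modular coincidence persists in all higher powers.
Since $\gamma<0.1281$, we obtain the following.

\begin{corollary}
Under this assumption, an admissible primitive LSS with sufficiently many
components is pure point diffractive if and only if $\Phi^k$ admits a modular
coincidence for $k=\lfloor0.1281\,m^3\rfloor$. \qed
\end{corollary}

\section{Remarks on Complexity}\label{sec:complex}

The quadratic bound conjectured in \cite{FS07} is not proved here, and neither
is a bound of order $o(m^3)$. By Example \ref{subsec:every}, each of them would
imply the corresponding bound for all synchronizing automata. Our argument
still pays a quadratic price for each of linearly many compressions.

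The estimate is weakest at $r=(3+\sqrt3)/12\approx0.39$ and
$c=\frac14+\frac r2$. In this situation, a short word already removes a
positive proportion of the states. A shortest merging path may then spend
quadratic time outside $R$, where Proposition \ref{prop:double} gives less
information.

The result is asymptotic. The threshold $m_0$ produced by the proof is very
large, so for small $m$ the bound of Pin and Frankl should be used instead.

\section{Examples of Substitutions}\label{sec:examples}

\subsection{Every automaton occurs}\label{subsec:every}
Take a strongly connected synchronizing automaton with letters
$a_1,\ldots,a_q$. Let $L=\Z$, $Q=2q+3$ and $D=\{-q-1,\ldots,q+1\}$. Let the
digits $-1,0,1$ act as the identity, and let $\pm(j+1)$ act as $a_j$. Give the
point $0$ the color $1$. If $x$ has color $i$, give $Qx+z$ the color $iz$. This
colors all of $\Z$ consistently, since the digit $0$ acts trivially and each
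nonzero integer is uniquely of the form $Qx+z$, with $x$ of smaller absolute
value.

The result is an admissible LSS. It is primitive, because its substitution
matrix is irreducible with positive diagonal. The points $0$ and $1$ have the
same color, so $L'=L$. By Lemma \ref{lem:dictionary}, $\kappa(\V,\Phi)$ is the
length of a shortest reset word of the given automaton. Hence any general bound
for modular coincidences is also a bound in \Cerny's problem.

\subsection{The substitution of Frettl\"oh and Sing}
The conjecture in \cite[Section 5]{FS07} was based on computations for the rule
\[
 i\mapsto i\;\,(i+1)\quad(1\le i<m),\qquad m\mapsto1\;\,1 .
\]
Its second position permutes the colors cyclically. Its first position sends
$m$ to $1$ and fixes all other colors. This is \Cerny's automaton, whose
shortest reset word has length $(m-1)^2$, see \cite{Cer64}. With Example
\ref{subsec:every}, we see that the optimal bound for $\kappa(\V,\Phi)$ lies
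between $(m-1)^2$ and $(\gamma+o(1))m^3$.

\end{document}
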